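\documentclass[a4paper,reqno,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Weyl}{Weyl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Non-compactness above the geometric potential]{Non-compactness for Yamabe-type equations above the geometric potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian manifold of dimension $n\ge4$, we consider the equation $\Delta_gu+\kappa u=u^{2^*-1}$ with $\Delta_g+\kappa$ coercive. We prove that its set of positive solutions is unbounded in $L^\infty$ as soon as $\kappa$ exceeds the geometric potential $\frac{n-2}{4(n-1)}\Scal_g$ at one point. No smallness, symmetry or curvature assumption is needed. Together with a theorem of Druet, this characterizes compactness in dimensions four and five. For small linear perturbations of the Yamabe equation, we remove the assumption on the Weyl tensor from the blow-up theorem of Esposito, Pistoia and V\'etois, and we obtain solutions with any number of bubbles when $n\neq6$.
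\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge3$. This paper deals with the set of solutions of
\begin{equation}\label{E}
\Delta_gu+\kappa u=u^{2^*-1},\quad u>0\quad\text{in }M,
\end{equation}
where $\Delta_g:=-\operatorname{div}_g\nabla$, $2^*:=\frac{2n}{n-2}$ and $\kappa\in C^{0,\alpha}(M)$, $\alpha\in(0,1)$. Solutions can exist only if $\Delta_g+\kappa$ is coercive. When $\kappa$ is the \emph{geometric potential}
$$\kappa_0:=\alpha_n\Scal_g,\qquad\alpha_n:=\frac{n-2}{4(n-1)},$$
\eqref{E} is the Yamabe equation, and coercivity means that the Yamabe invariant $\mu_g(M)$ is positive. We write $(M,g)\ne\mathbb S^n$ if $(M,g)$ is not conformally equivalent to the round sphere, and l.c.f.\ for locally conformally flat.

\medskip
If $(M,g)\ne\mathbb S^n$, the solution set of the Yamabe equation is compact for $n\le24$ by Khuri--Marques--Schoen~\cite{KMS}. It may fail to be compact for $n\ge25$ by Brendle~\cite{Bre2} and Brendle--Marques~\cite{BM}. Druet showed that $\kappa_0$ acts as a threshold among smooth coercive potentials:
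\begin{itemize}
\item[(D1)] The solution set of \eqref{E} is compact if $\kappa<\kappa_0$ in $M$. For $n\le5$ it suffices that $\kappa\le\kappa_0$, except for the Yamabe equation on the sphere~\cite{Dru2}.
\item[(D2)] If $n\ge4$, $n\ne6$ and $\kappa-\kappa_0$ vanishes nowhere, then sets of solutions which are bounded in $H^1(M)$ are compact~\cite{Dru1}.
\end{itemize}

Above the threshold, non-compactness for a fixed equation has been obtained with the help of symmetries. Chen--Wei--Yan~\cite{CWY} ($n\ge5$) and V\'etois--Wang~\cite{VW} ($n=4$) proved it on the round sphere for constant $\kappa>\kappa_0$. On general manifolds, Esposito--Pistoia--V\'etois~\cite{EPV} studied the family
\begin{equation}\label{Ee}
\Delta_gu+(\kappa_0+\eps h)u=u^{2^*-1},\quad u>0\quad\text{in }M,
\end{equation}
for $n\ge4$, $\mu_g(M)>0$, $(M,g)\ne\mathbb S^n$ and $\max_Mh>0$. Their main theorem gives solutions which blow up as $\eps\to0^+$. When $n\ge6$ and $(M,g)$ is not l.c.f., it requires $|\Weyl_g|$ to be bounded away from zero on $\{h>0\}$. They also found solutions with any number of bubbles, in the l.c.f.\ case for $n\ge7$, and in the non-l.c.f.\ case for $n\ge6$ with $h$ depending on that number. Clusters and towers of bubbles were later constructed by Pistoia--Vaira~\cite{PV}, Thizy--V\'etois~\cite{TV}, Morabito--Pistoia--Vaira~\cite{MPV} and Premoselli~\cite{Pre}, under non-degeneracy or symmetry assumptions or for specially chosen potentials; see also Robert--V\'etois~\cite{RV}. Recently, Chen--Ma~\cite{CM} completed the work of Bahri--Brezis~\cite{BB} by showing that \eqref{E} has at least one solution for every smooth coercive potential.

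\medskip
Our main result is that the parameter $\eps$ and all the geometric assumptions can be dispensed with: compactness already fails for each single equation.

\begin{theorem}\label{T1}{\bf (non-compactness above the geometric potential)}
Let $(M,g)$ be a closed manifold of dimension $n\ge4$, and let $\kappa\in C^{0,\alpha}(M)$ be such that $\Delta_g+\kappa$ is coercive. If $\kappa>\kappa_0$ at some point of $M$, then \eqref{E} has a sequence of solutions $u_j\in C^{2,\alpha}(M)$ with $\max_Mu_j\to\infty$.
\end{theorem}

The statement is false for $n=3$, where compactness persists slightly above $\kappa_0$ by Li--Zhu~\cite{LZ}. Combining Theorem~\ref{T1} with (D1) and (D2), we obtain at once:

\begin{corollary}\label{C1}
Let $\kappa$ be smooth and $\Delta_g+\kappa$ be coercive.
\begin{itemize}
\item[(i)] If $n\in\{4,5\}$, the solution set of \eqref{E} is compact if and only if $\kappa\le\kappa_0$ in $M$ and \eqref{E} is not the Yamabe equation on the sphere.
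\item[(ii)] If $n\ge4$, $n\ne6$ and $\kappa>\kappa_0$ in $M$, the solution set is unbounded in $H^1(M)$.
\end{itemize}
\end{corollary}

Theorem~\ref{T1} does not describe the shape of the solutions. For small perturbations we can prescribe it. Call $(u_\eps)_\eps$ a \emph{$k$-bubble family} if, up to $o(1)$ in $H^1(M)$, $u_\eps$ is a sum of $k$ standard bubbles whose scales and mutual interactions tend to zero (see Section~\ref{S2}). Then $\max_Mu_\eps\to\infty$ and $\|\nabla u_\eps\|_2^2\to kS^{n/2}$, where $S$ is the sharp Sobolev constant. The next result is \cite[Theorem~1.1]{EPV} without its assumption on the Weyl tensor.

\begin{theorem}\label{T2}{\bf (one bubble, with no condition on the Weyl tensor)}
Let $n\ge4$, $\mu_g(M)>0$, $(M,g)\ne\mathbb S^n$, and let $h\in C^{0,\alpha}(M)$ satisfy $\max_Mh>0$. Then \eqref{Ee} has a $1$-bubble family of solutions, defined for all small $\eps>0$. Every limit point $\xi_0$ of the centers lies in $\overline{\{h>0\}}$. If $n\ge6$, then either $\Weyl_g(\xi_0)=0$, or $\xi_0$ maximizes $h/|\Weyl_g|\in(0,+\infty]$ over $\{h>0\}$.
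\end{theorem}

\begin{theorem}\label{T3}{\bf (any number of bubbles)}
Let $(M,g)$ and $h$ be as in Theorem~\ref{T2}. If $n=6$, assume also that $\Weyl_g$ has no zero in $\overline{\{h>0\}}$. Then for every $k\ge2$, \eqref{Ee} has a $k$-bubble family of solutions, defined for all small $\eps>0$.
\end{theorem}

Thus, for $n\ne6$, uniform gradient bounds fail on each of these manifolds and for each such $h$. Theorems~\ref{T2} and~\ref{T3} use the positive mass theorem at the points where the Weyl tensor vanishes to high order. It is classical for $n\le7$ and for spin or l.c.f.\ manifolds; for the general case see Schoen--Yau~\cite{SY} and Brendle--Wang~\cite{BW}. Theorem~\ref{T1} does not use it.

\medskip
In the introduction of \cite{EPV}, uniform bounds are expected for potentials $\kappa_\eps\le\kappa_0$ converging in $C^2(M)$, in particular in the l.c.f.\ case. Our last result shows that this is false for $n\ge7$. Hence, for potentials of class $C^2$, the converse of Theorem~\ref{T1} fails in these dimensions.

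\begin{theorem}\label{T4}{\bf (non-compactness below the geometric potential)}
Let $n\ge7$ and $\mu_g(M)>0$, and assume that $\Weyl_g$ vanishes on a non-empty open set. Then there is $h\in C^2(M)$, $h\le0$, such that for every small $\eps>0$ the solution set of \eqref{Ee} is unbounded in $L^\infty(M)$.
\end{theorem}

Two questions are left open. We do not know whether the conclusion of Corollary~\ref{C1}(ii) holds under the sole assumptions of Theorem~\ref{T1}, nor whether the extra assumption for $n=6$ in Theorem~\ref{T3} is needed.

\medskip
The proof of Theorem~\ref{T1} builds on the method of Bahri--Coron~\cite{BC} and Bahri--Brezis~\cite{BB}, and takes three ideas from Chen--Ma~\cite{CM}: to place $k$ bubbles on one fiber of a piecewise linear map $M\to\R^{n-1}$, to intersect this family modulo two with a compact family of separated configurations, and to prescribe the local masses exactly. In \cite{CM} these ideas lead, for $n\ge6$, to a contradiction with the assumption that no solution exists. Here we construct, for all $n\ge4$ and without such an assumption, a min-max level which is strictly above the energy of $k$ bubbles, but only by $O(k^{-1/2})$. Such levels cannot all come from a compact set of solutions. Theorems~\ref{T2} and~\ref{T3} follow the finite dimensional reduction of \cite{EPV}. Where the Weyl tensor vanishes, we replace the expansion of the reduced energy by a sign, which we derive from the test functions of Brendle~\cite{Bre1}.

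\medskip
Section~\ref{S2} states the main intermediate results and deduces Theorems~\ref{T1}, \ref{T2} and~\ref{T4} from them. The min-max level is constructed in Section~\ref{S3}, and the reduced energy is estimated in Section~\ref{S4}. Theorem~\ref{T3} is proved in Section~\ref{S5}, up to a derivative estimate given in Section~\ref{S6}. The reduction is carried out in the appendix.

\section{Scheme of the proof}\label{S2}

Set $p:=2^*-1$ and $m:=\frac{n-2}2$. Integrals are taken on $M$ with respect to $dv_g$ unless otherwise stated, and $A\asymp B$ means $cB\le A\le CB$ with $c,C>0$. On $H^1(M)$ we define
$$\|u\|_\kappa^2:=\int\big(|\nabla u|^2+\kappa u^2\big),\qquad I_\kappa(u):=\frac12\|u\|_\kappa^2-\frac1{2^*}\int u_+^{2^*}.$$
The standard bubbles in $\R^n$ are $U_\delta(y):=(n(n-2))^{m/2}\delta^m(\delta^2+|y|^2)^{-m}$. With $S$ the best constant in $S\|u\|_{2^*}^2\le\|\nabla u\|_2^2$ on $\R^n$, they satisfy
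$$\int_{\R^n}|\nabla U_\delta|^2=\int_{\R^n}U_\delta^{2^*}=\sigma:=S^{n/2},$$
and their energy is $c_0:=\sigma/n$. We fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, such that $\chi^p$ is smooth.

\medskip
Theorem~\ref{T1} rests on the following result, proved in Section~\ref{S3}.

\begin{proposition}\label{P1}
Under the assumptions of Theorem~\ref{T1}, there is $C>0$ such that, for every sufficiently large power of two $k$, the functional $I_\kappa$ has a Palais--Smale sequence at a level in $(kc_0,\,kc_0+Ck^{-1/2}]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T1}]
The negative parts of a Palais--Smale sequence tend to zero. By Struwe's decomposition (\cite{Str}, and \cite[Chapter~3]{DHR} on manifolds), its level is the energy of a non-negative solution plus an integer multiple of $c_0$. For large $k=2^j$ we thus obtain a non-negative solution $u_j$ with
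$$I_\kappa(u_j)=l_jc_0+\eta_j,\qquad l_j\in\mathbb Z,\quad0<\eta_j\le C2^{-j/2}.$$
In particular $u_j\not\equiv0$, so $u_j$ is a positive classical solution.

Suppose that a subsequence is bounded in $L^\infty$. By elliptic estimates we may assume that it converges in $C^{2,\alpha}$ to a solution $u_\infty$. Coercivity gives $\|u_j\|_{2^*}\ge c$, so $u_\infty>0$. Then $l_j$ is eventually constant and $I_\kappa(u_j)-I_\kappa(u_\infty)=\eta_j\ne0$.

However, all solutions close to $u_\infty$ have the same energy, by the argument of Simon~\cite{Sim}. Indeed, near the positive function $u_\infty$, the map $u\mapsto\Delta_gu+\kappa u-u^p$ from $C^{2,\alpha}$ to $C^{0,\alpha}$ is real analytic and Fredholm. The Lyapunov--Schmidt procedure identifies the nearby solutions, and their energies, with the critical points and values of a real analytic function of finitely many variables. By the \L ojasiewicz inequality, such a function is locally constant on its critical set. This contradiction shows that $\max_Mu_j\to\infty$.
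\end{proof}

We turn to \eqref{Ee}. From here on, except in Section~\ref{S3}, we assume $\mu_g(M)>0$ and normalize $|h|\le1$. We write $L:=\Delta_g+\kappa_0$, $\|\cdot\|:=\|\cdot\|_{\kappa_0}$ and $J_\eps:=I_{\kappa_0+\eps h}$. Gradients, Hessians and orthogonality refer to the scalar product $\langle\cdot,\cdot\rangle$ of this norm. The Green's function of $L$ satisfies $G\asymp d_g^{\,2-n}$.

By Lee--Parker~\cite{LP}, there are metrics $g_\xi=\Lambda_\xi^{4/(n-2)}g$, smooth in $\xi\in M$, with $\Lambda_\xi(\xi)=1$ and $\det g_\xi=1+O(|y|^{n+2})$ in $g_\xi$-normal coordinates $y$ at $\xi$. Fix $r_0>0$ small. For $a=(\delta,\xi)\in(0,1)\times M$, define
$$B_a:=\Lambda_\xi\,\chi(|y|/r_0)\,U_\delta(y),\qquad W_a:=L^{-1}(B_a^p),\qquad\theta_a:=\Big(\frac{\delta}{\delta^2+d_g(\cdot,\xi)^2}\Big)^m.$$
Let $D_0:=\delta\partial_\delta$, and for $1\le l\le n$ let $D_l$ be $\delta$ times the derivative in $\xi$ along the $l$-th vector of a local orthonormal frame. Put $Z_{a,l}:=D_lW_a$. For $\ba=(a_1,\dots,a_k)$ we abbreviate $\theta_i:=\theta_{a_i}$, $B_i:=B_{a_i}$, $W_i:=W_{a_i}$, and we set
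$$W_\ba:=\sum_iW_i,\qquad K_\ba:=\operatorname{span}\{Z_{a_i,l}\},\qquad q_{ij}:=\Big(\frac{\delta_i\delta_j}{\delta_i^2+\delta_j^2+d_g(\xi_i,\xi_j)^2}\Big)^m.$$
The projections onto $K_\ba$ and $K_\ba^\perp$ are $\Pi$ and $\Pi^\perp$. A $k$-bubble family is one with $\|u_\eps-\sum_iB_i\|\to0$, $\delta_i\to0$ and $q_{ij}\to0$ for $i\ne j$.

We use the elementary estimate, valid for $0<\beta<2^*/2$ and $0\le t\le1$,
\begin{equation}\label{conv}
\int(t+d_g(x,\cdot))^{-2m\beta}\,\theta_a^{2^*-\beta}\asymp\delta^{m\beta}\,(t+\delta+d_g(x,\xi))^{-2m\beta}.
\end{equation}
If $D^j$ is a product of $j\le2$ of the $D_l$, then $|D^j(B_a^p)|\le C\theta_a^p$. Hence \eqref{conv} gives
\begin{equation}\label{basic}
W_a\asymp\theta_a,\qquad|D^jW_a|\le C\theta_a,\qquad|LD^jW_a|\le C\theta_a^p,\qquad\int\theta_i^{2^*-\beta}\theta_j^\beta\asymp q_{ij}^\beta.
\end{equation}
Moreover $\int\theta_a^2\asymp\tau(\delta)$, where $\tau(\delta):=\delta^2\ln\frac1\delta$ if $n=4$ and $\tau(\delta):=\delta^2$ if $n\ge5$.

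Let $\mathcal D_k$ be the set of all $\ba$ with $\delta_i\le\eta$ and $q_{ij}\le\eta$ for $i\ne j$. The small number $\eta$ depends on $k$ and may be decreased finitely many times. Unless otherwise stated, $o(1)$ tends to zero with $\eps+\sum\delta_i+\sum_{i\ne j}q_{ij}$. The next result is proved in the appendix.

\begin{proposition}\label{P2}
For $0\le\eps\le\eta$ and $\ba\in\mathcal D_k$ there is a function $u=u_{\eps,\ba}=W_\ba+\phi$, of class $C^1$ in $(\eps,\ba)$, with $\phi\in K_\ba^\perp$ and $\nabla J_\eps(u)\in K_\ba$. Setting $\mathcal F_\eps(\ba):=J_\eps(u)-kc_0$, we have:
\begin{itemize}
\item[(i)] $\|\phi\|+\|\nabla J_\eps(u)\|\le C\|\nabla J_\eps(W_\ba)\|=o(1)$, and $|\phi|\le\min(\frac12,o(1))\,W_\ba$ in $M$.
\item[(ii)] $\partial_\eps\mathcal F_\eps=\frac12\int hu^2$. If $D$ is one of the $D_l$ acting on one of the $a_i$, then
$$D\mathcal F_\eps=\langle\nabla J_\eps(u),DW_\ba\rangle+O(\|\nabla J_\eps(u)\|\,\|\phi\|).$$
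If $\ba$ is a critical point of $\mathcal F_\eps$, then $u$ solves \eqref{Ee}.
\item[(iii)] If $\|v-W_\ba\|\le c$ and $A:=\|\Pi(v-W_\ba)\|$, then
$$|J_\eps(v)-J_\eps(u)|\le C\big(\|\Pi^\perp\nabla J_\eps(v)\|^2+A\|\nabla J_\eps(v)\|+A^2\big).$$
\end{itemize}
\end{proposition}

For $k=1$ we write $f_\eps$ instead of $\mathcal F_\eps$. Let $\tau_1(\delta)$ be $0$ if $n\le5$, $\delta^4\ln\frac1\delta$ if $n=6$, and $\delta^4$ if $n\ge7$. In Section~\ref{S4} we prove:

\begin{proposition}\label{P3}
There is $b_n>0$ such that, uniformly in $\xi$,
\begin{equation}\label{f0}
f_0(a)=-b_n|\Weyl_g(\xi)|^2\tau_1(\delta)+O(\delta^{n-2}+\delta^5).
\end{equation}
If $(M,g)\ne\mathbb S^n$, then also $f_0(a)\le-c\,\delta^{n-2}$ for all $\xi\in M$ and all small $\delta$.
\end{proposition}

By Proposition~\ref{P2},
\begin{equation}\label{fe}
f_\eps(a)=f_0(a)+\frac12\int_0^\eps\Big(\int hu_{s,a}^2\Big)ds,\qquad u_{s,a}\asymp\theta_a.
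\end{equation}
The integral of $\theta_a^2$ outside a fixed ball about $\xi$ is $O(\delta^{n-2})=o(\tau(\delta))$. So, if $(M,g)\ne\mathbb S^n$,
\begin{align}
f_\eps(a)&\le C\eps\tau(\delta)-c\,\delta^{n-2},\label{up}\\
f_\eps(a)&\ge c\,\eps h(\xi)\tau(\delta)+f_0(a)\quad\text{if }h(\xi)>0\text{ and }\delta\le\delta(\xi).\label{low}
\end{align}
Note that $f_0(a)=o(\tau(\delta))$ by \eqref{f0}. For the same reason, $f_\eps(a)\le(C_r\eps-c)\delta^{n-2}$ if $h\le0$ on the ball of radius $r$ about $\xi$. Therefore
\begin{equation}\label{loc}
f_\eps(a)>0\quad\Longrightarrow\quad\delta+d_g(\xi,\{h>0\})\to0\ \text{ uniformly as }\eps\to0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T2}]
By \eqref{low}, $\sup f_\eps>0$. By \eqref{up}, for small $\eps$ this supremum is attained at an interior point $a_\eps=(\delta_\eps,\xi_\eps)$ of $\mathcal D_1$. By Proposition~\ref{P2} and \eqref{loc}, $u_{\eps,a_\eps}$ is a $1$-bubble family of solutions, and $\xi_0\in\overline{\{h>0\}}$.

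Let $n\ge6$ and $\Weyl_g(\xi_0)\ne0$. Since $u_{s,a}=(1+o(1))W_a$, \eqref{f0} and \eqref{fe} give
$$f_\eps(a)=(b_n'h(\xi)+o(1))\,\eps\delta^2-(b_n|\Weyl_g(\xi)|^2+o(1))\,\tau_1(\delta),\qquad b_n':=\tfrac12\textstyle\int_{\R^n}U_1^2.$$
Define $\delta_*\to0$ by $\tau_1(\delta_*)=\eps\delta_*^2$. Then $f_\eps(s\delta_*,\xi)/(\eps\delta_*^2)$ tends to $b_n'h(\xi)s^2-b_n|\Weyl_g(\xi)|^2s^4$, uniformly for $\xi\in M$ and bounded $s$. Moreover $f_\eps(a_\eps)>0$ forces $\delta_\eps=O(\delta_*)$ when $\xi_\eps\to\xi_0$. Hence $\xi_0$ maximizes the supremum in $s$ of this limit, which on $\{h>0\}$ is a multiple of $h^2/|\Weyl_g|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
We use shrinking perturbations with disjoint supports, as in \cite{Bre2}. Take $x_\infty$ in the open set where $\Weyl_g=0$. For $j\ge j_0$, with $j_0$ large, take $x_j$ at distance $2^{-j}$ from $x_\infty$, and put $r_j:=2^{-j^2}$ and
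$$h:=-\sum_jr_j^{5/2}\chi\big(d_g(\cdot,x_j)/r_j\big)\in C^2(M).$$
For $R\ge2$ consider the box $P_j:=\{r_j/R\le\delta\le Rr_j,\ d_g(\xi,x_j)\le R^2r_j\}$. As $j\to\infty$ with $R$ fixed, on $P_j$ we have $f_0=O(r_j^5)$ by \eqref{f0}. The terms of $h$ other than the $j$-th contribute $O(r_j^{n-2}2^{Cj})=o(r_j^{9/2})$ to $\int|h|\theta_a^2$. The $j$-th term contributes at least $cr_j^{9/2}$ at $a=(r_j,x_j)$, and at most $CR^{-2}r_j^{9/2}$ on $\partial P_j$.

Fix $R$ large and $\eps\in(0,\eta]$. By \eqref{fe}, $f_\eps(r_j,x_j)<\min_{\partial P_j}f_\eps$ for large $j$. So $f_\eps$ has a local minimum in $P_j$, which gives a solution with maximum $\asymp r_j^{-m}$.
\end{proof}

\section{The min-max level}\label{S3}

In this section we prove Proposition~\ref{P1}, and we write $I:=I_\kappa$.

Fix a smooth triangulation of $M$. Let $F:M\to\R^{n-1}$ be affine on each simplex, with generic values at the vertices, so that $F$ has rank $n-1$ on each $n$-simplex. A fiber of $F$ meets each simplex in at most a segment. Hence there is $R>0$ such that, for large $k$,
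\begin{equation}\label{fiber}
\text{among any $k$ points of one fiber of $F$, two are at distance at most }R/k.
\end{equation}
Choose $x_0$ inside an $n$-simplex with $\kappa(x_0)>\kappa_0(x_0)$. Use affine coordinates $x=(x',x_n)$ centered at $x_0$ in which $F(x)=F(x_0)+x'$. The balls $B(y,r)$ below refer to these coordinates.

\begin{lemma}\label{L1}
There are a ball $\Omega=B(0,r_1)$ inside this simplex and $c>0$ such that
$$\|v\|_\kappa^2\ge S\|v\|_{2^*}^2+c\|v\|_2^2\qquad\text{for all }v\in H^1_0(\Omega).$$
\end{lemma}

\begin{proof}
Let $e:=\kappa(x_0)-\kappa_0(x_0)$. Choose $\tilde g=\Lambda^{4/(n-2)}g$ with $\Lambda(x_0)=1$ and $\alpha_n\Scal_{\tilde g}(x_0)=-e/2$. By Druet~\cite{Dru3}, the Euclidean isoperimetric inequality holds in a neighborhood of any point of negative scalar curvature. By symmetrization, so does the sharp Euclidean Sobolev inequality. Applying it to $v/\Lambda$ in the metric $\tilde g$, and using conformal covariance, we get
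$$S\|v\|_{2^*}^2\le\int|\nabla v|^2+\int\big(\kappa_0-\alpha_n\Lambda^{4/(n-2)}\Scal_{\tilde g}\big)v^2.$$
The last coefficient is at most $\kappa-e/4$ near $x_0$.
\end{proof}

Let $k=2^j$. We use the binary tree configurations familiar from Gromov's waist theorem~\cite{Gro}. Label $k$ points by the words $i=(i_1,\dots,i_j)\in\{\pm1\}^j$. Given a unit vector $\omega_w\in\R^n$ for each of the $k-1$ words $w$ of length less than $j$, put
$$y_i:=r_1\sum_{l=1}^j4^{-l}\,i_l\,\omega_{(i_1,\dots,i_{l-1})}\in\Omega.$$
These $k$ points are distinct. The vector $\omega_w$ is a multiple of the difference between the means of the $y_i$ over the two subtrees below $w$. So the configurations $y=(y_i)_i$ form a closed manifold $Y\cong(\mathbb S^{n-1})^{k-1}$. The automorphism group $\mathfrak G$ of the tree has order $2^{k-1}$ and acts freely on $Y$ by permuting the labels. The map
\begin{equation}\label{sec}
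Y\ni y\longmapsto\big[(F(y_i))_i\big]\in V:=(\R^{n-1})^k/\text{diagonal}
\end{equation}
is a linear isomorphism applied to $(\omega_w')_w$. Its zeros are therefore non-degenerate and given by $\omega_w=\pm e_n$ for all $w$. They form a single $\mathfrak G$-orbit.

Fix $r=r(k)>0$ such that, for all $y\in Y$, the balls $B(y_i,3r)$ are disjoint and contained in $\Omega$. Let $\chi_i:=\cos\big(\frac\pi2(1-\chi(|x-y_i|/r))\big)$, and let $\chi_0\ge0$ be the smooth function with $\chi_0^2+\sum_i\chi_i^2=1$. Let $\rho:=\min\{1,(\frac4r\min_i|x-y_i|-1)_+\}$, extended by $1$ outside $\Omega$. Thus $\rho=0$ on each $B(y_i,r/4)$ and $\rho=1$ on the support of $\chi_0$. For $s>0$, define a continuous map $\Theta:H^1(M)\times Y\to\R^k\times(\R^n)^k\times\R$ by
$$\Theta(u,y):=\bigg(\Big(\int(\chi_iu_+)^{2^*}-\sigma\Big)_i,\ \Big(\int(x-y_i)(\chi_iu_+)^{2^*}\Big)_i,\ \frac1s\int u_+^2+\frac2\sigma\int\rho u_+^{2^*}-1\bigg).$$

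\begin{lemma}\label{L2}
For each $k$ there is $c_k>0$ such that, for all small $s$, $\Theta(u,y)=0$ implies $I(u)\ge kc_0+c_ks$.
\end{lemma}

\begin{proof}
Otherwise there are sequences $s\to0$, $y\to\bar y$ and $u$ with $\Theta(u,y)=0$ and $I(u)\le kc_0+o(s)$. Since $I(u_+)\le I(u)$, we may assume $u\ge0$. The constraints bound $\|u\|_{2^*}$, so $u$ is bounded in $H^1$, and $\|u\|_2^2\le s$.

\emph{Step 1: concentration.} By Lions' lemma~\cite{Lio}, along a subsequence $u^{2^*}dv_g\rightharpoonup\nu=\sum_l\nu_l\delta_{x_l}$, and $|\nabla u|^2dv_g$ converges weakly to a measure which dominates $S\sum_l\nu_l^{2/2^*}\delta_{x_l}$. Let $\sigma-b_i$ be the $\nu$-mass of $\overline B(\bar y_i,r/2)$, and let $b$ be the remaining mass. The constraints give $b_i\ge0$ and $\sum b_i\le b\le\sigma/2$. The function $t\mapsto t^{2/2^*}$ is subadditive, and $St^{2/2^*}>t$ for $0<t<\sigma$. Hence
$$kc_0\ge\frac12\Big(\sum_i(\sigma-b_i)+Sb^{2/2^*}\Big)-\frac1{2^*}\Big(\sum_i(\sigma-b_i)+b\Big)\ge kc_0+\frac12\big(Sb^{2/2^*}-b\big).$$
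So $b=0$ and equality holds throughout. Each ball then carries exactly one atom, which lies at $\bar y_i$ by the second constraint. Thus both measures converge to $\sigma\sum_i\delta_{\bar y_i}$. In particular $\int\rho u^{2^*}\to0$ and $\|u\|_2^2=(1+o(1))s$.

\emph{Step 2: the outer part.} The localization formula and Lemma~\ref{L1} give
$$\|u\|_\kappa^2\ge\sum_i\|\chi_iu\|_\kappa^2+\|\chi_0u\|_\kappa^2-Cs\ge k\sigma+\|\chi_0u\|_\kappa^2-Cs.$$
Since $0\le1-\sum_i\chi_i^{2^*}\le C\chi_0^2$, H\"older's inequality gives
$$0\le\int u^{2^*}-k\sigma\le C\|\chi_0u\|_{2^*}^2\Big(\int\rho u^{2^*}\Big)^{2/n}=o\big(\|\chi_0u\|_\kappa^2\big).$$
From $I(u)\le kc_0+o(s)$ we deduce
\begin{equation}\label{outer}
\|\chi_0u\|_\kappa^2=O(s),\qquad\int u^{2^*}=k\sigma+o(s),\qquad\int_{B(y_i,2r)}u^{2^*}=\sigma+o(s).
\end{equation}

\emph{Step 3: $\int u^p=o(\sqrt s)$.} By H\"older's inequality, $\int u^p$ is $O(s^{p/2})$ if $n\ge6$ and $O(s^{3/4})$ if $n=5$. Let $n=4$, so that $p=3$. By \eqref{outer}, it suffices to show that $\int w^3=o(\|w\|_2)$ for $w=\chi_iu$. By Step 1, $w$ is an extremizing sequence for the Euclidean Sobolev inequality in normal coordinates at $\bar y_i$. By \cite{Lio}, after translations and dilations it becomes a sequence $\tilde w\to U_1$ in $L^4(\R^4)$. These operations do not change the Euclidean ratio $\int w^3/\|w\|_2$. For every $A>0$,
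$$\int_{\R^4}\tilde w^3\le C_A+\|\tilde w\|_2\,\|\tilde w\|_{L^4(|y|>A)}^2,$$
and $\|\tilde w\|_2\to\infty$ because $U_1\notin L^2(\R^4)$. The claim follows on letting $A\to\infty$.

\emph{Step 4: conclusion.} Let $v_i$ be the projection of $u$ onto $H^1_0(B(y_i,2r))$ for the scalar product of $\|\cdot\|_\kappa$, and let $z:=u-\sum_iv_i$. Then
$$\|u\|_\kappa^2=\sum_i\|v_i\|_\kappa^2+\|z\|_\kappa^2,\qquad\|z\|_\kappa\le\|\chi_0u\|_\kappa=O(\sqrt s).$$
Since $\Delta_gz+\kappa z=0$ in $B(y_i,2r)$, we have $|z|\le C\sqrt s$ in $B(y_i,r)$. Outside these smaller balls $\chi_0=1$. So Step 3 yields
$$\int u^p|z|\le C\sqrt s\int u^p+\|\chi_0u\|_{2^*}^p\|z\|_{2^*}=o(s).$$
In $B(y_i,2r)$ we have $\big||v_i|^{2^*}-u^{2^*}\big|\le C(u^p|z|+|z|^{2^*})$. With \eqref{outer}, this gives $\|v_i\|_{2^*}^{2^*}=\sigma+o(s)$. By Lemma~\ref{L1} and coercivity,
$$\|u\|_\kappa^2\ge k\sigma+c\sum_i\|v_i\|_2^2+\|z\|_\kappa^2+o(s)\ge k\sigma+c'\|u\|_2^2+o(s).$$
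Thus $I(u)\ge kc_0+\frac{c'}2s+o(s)$, a contradiction.
\end{proof}

We now define the test functions. With $d=d_g(\cdot,\xi)$, let $w_{t,\xi}:=\chi(t^{-1/4}d)\,U_t(d)$. For $\lambda\in[\frac12,\frac32]^k$, $\xi\in M^k$ and $0<t\le1/k$, let
$$\gamma(\lambda,\xi,t):=\Big(\sum_i\lambda_i^2\,w_{t,\xi_i}^2\Big)^{1/2}.$$
This map is continuous into $H^1(M)$ and invariant under permutations of the labels.

\begin{lemma}\label{L3}
There is $C$, independent of $k$, such that for large $k$ we have $I(\gamma)\le kc_0+Ckt^{3/2}$. Moreover $I(\gamma)<kc_0$ if $|\lambda_i-1|=\frac12$ for some $i$, or if $d_g(\xi_i,\xi_l)\le Rt$ for some $i\ne l$.
\end{lemma}

\begin{proof}
Both $\|w_{t,\xi}\|_\kappa^2$ and $\int w_{t,\xi}^{2^*}$ equal $\sigma+O(t^{3/2})$: the cutoff costs $O(t^{3(n-2)/4})$, and the metric and the potential cost $O(t^2\ln\frac1t)$. Put $u_i:=\lambda_iw_{t,\xi_i}$. Then $I(u_i)\le c_0+Ct^{3/2}$, and $I(u_i)\le c_0-c$ if $|\lambda_i-1|=\frac12$. Since $\gamma^2=\sum u_i^2$ and $|\nabla\gamma|^2\le\sum|\nabla u_i|^2$,
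$$I(\gamma)\le\sum_iI(u_i)-\frac1{2^*}\int\Big(\gamma^{2^*}-\sum_iu_i^{2^*}\Big).$$
The last integrand is non-negative, and at least $(u_i^2+u_l^2)^{2^*/2}-u_i^{2^*}-u_l^{2^*}$ for any $i\ne l$. If $d_g(\xi_i,\xi_l)\le Rt$, then $u_i\asymp u_l\asymp t^{-m}$ on the ball of radius $t$ about $\xi_i$, so the integral is at least a positive constant depending on $R$. It remains to note that $kt^{3/2}\le k^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
Fix a large $k=2^j$, then a small $s$, and let $\ell:=kc_0+c_ks$. Let $\mathcal P$ be the manifold of all $P=(\lambda,\xi,t)$ with $|\lambda_i-1|<\frac12$, $0<t<1/k$ and distinct $\xi_i$. By \eqref{fiber} and Lemma~\ref{L3}, the set
$$\Sigma:=\{P\in\mathcal P:\ F(\xi_i)\text{ is independent of }i,\ I(\gamma(P))\ge\ell\}$$
is compact. Let $(\Phi_T)_{T\ge0}$ be the flow of $-\nabla I/(1+\|\nabla I\|_\kappa)$, and define
$$\Psi_T(P,y):=\Big(\big[(F(\xi_i))_i\big],\ \Theta\big(\Phi_T(\gamma(P)),y\big)\Big),\qquad(P,y)\in\mathcal P\times Y.$$
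We claim that $\Psi_T$ has a zero for every $T$.

The group $\mathfrak S_k\times\mathfrak G$ acts freely on $\mathcal P\times Y$. The map $\Psi_T$ is equivariant when $\mathfrak S_k$ acts on $V$ and $\mathfrak G$ permutes the components of $\Theta$. So $\Psi_T$ is a continuous section of a vector bundle over the quotient manifold. The rank of this bundle and the dimension of its base both equal $(n-1)(k-1)+k+nk+1$. Since $I$ does not increase along the flow, Lemma~\ref{L2} shows that all zeros lie in the compact set $\Sigma\times Y$. Hence the number of zeros modulo two, that is, the localized Euler number of the section, is defined and independent of $T$. We compute it at $T=0$.

At a zero of $\Psi_0$ we have $ct^2\le\int\gamma^2\le s$, so the supports of the $w_{t,\xi_i}$ have diameter $O(s^{1/8})$. By the first constraint, each of the $k$ balls $B(y_i,r)$ meets one of these $k$ supports, and different balls meet different supports. After relabeling, the second constraint gives $|\xi_i-y_i|=O(s^{1/8})$. Thus, up to the action of $\mathfrak S_k$, all zeros lie in
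$$\mathcal N:=\{(P,y):\ |\xi_i-y_i|<r/8\text{ for all }i,\ t_1<t<t_2\}.$$
Here $t_2$ is small and independent of $s$, so that $w_{t,\xi_i}$ is supported in $B(\xi_i,r/16)$ on $\overline{\mathcal N}$, and $t_1$ is very small depending on $s$. The image of $\mathcal N$ in the quotient is $\mathcal N/\mathfrak G$, for the diagonal action. On $\overline{\mathcal N}$,
$$\Theta(\gamma,y)=\bigg(\Big(\lambda_i^{2^*}\!\int w_{t,\xi_i}^{2^*}-\sigma\Big)_i,\ \Big(\lambda_i^{2^*}\!\int(x-y_i)w_{t,\xi_i}^{2^*}\Big)_i,\ \frac1s\sum_i\lambda_i^2\int w_{t,\xi_i}^2-1\bigg).$$
Fix $t_*\in(t_1,t_2)$. On each face of $\partial\mathcal N$, the corresponding component of this map has positive scalar product with that of $\big((\lambda_i-1)_i,(\xi_i-y_i)_i,t-t_*\big)$. The linear homotopy between the two maps is equivariant and has no zeros on $\partial\mathcal N$. At its end, the zeros are given by $\lambda_i=1$, $\xi=y$, $t=t_*$, with $y$ a zero of \eqref{sec}. This is one non-degenerate zero in the quotient, and the claim follows.

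By the claim and Lemma~\ref{L2}, the nested compact sets $\{P\in\Sigma:I(\Phi_T(\gamma(P)))\ge\ell\}$ are non-empty. They have a common point $P$. Along the trajectory of $\gamma(P)$, the energy stays in $[\ell,kc_0+Ck^{-1/2}]$ for all time, by Lemma~\ref{L3}. This trajectory contains the required Palais--Smale sequence.
\end{proof}

\section{The reduced energy}\label{S4}

In this section we prove Proposition~\ref{P3}. We write $d=d_g(\cdot,\xi)$ and $\chi=\chi(|y|/r_0)$. By \cite[Theorem~5.1]{LP}, $\Scal_{g_\xi}=O(|y|^2)$, and its mean over $\{|y|=t\}$ is $-\frac1{12n}|\Weyl_g(\xi)|^2t^2+O(t^4)$. By conformal covariance,
\begin{equation}\label{err}
E_a:=LB_a-B_a^p=\alpha_n\Lambda_\xi^p\Scal_{g_\xi}\chi U_\delta+O(d^n\theta_a),\qquad|E_a|+|D_0E_a|\le Cd^2\theta_a.
\end{equation}
Also $\nabla J_0(B_a)=B_a-W_a=L^{-1}E_a$, and Hardy's inequality gives $\|L^{-1}E_a\|\le C\|dE_a\|_2$.

\begin{proof}[Proof of \eqref{f0}]
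We have $\|\nabla J_0(B_a)\|^2\le C\int d^6\theta_a^2=O(\delta^{n-2}+\delta^5)$. By Proposition~\ref{P2}(iii), $f_0(a)$ differs by at most this amount from
$$J_0(B_a)-c_0=\frac{\alpha_n}2\int_{\R^n}\Scal_{g_\xi}\chi^2U_\delta^2\,dy+O(\delta^{n-2}).$$
Integration in polar coordinates gives \eqref{f0}.
\end{proof}

Assume now $(M,g)\ne\mathbb S^n$, and let $N:=\lfloor\frac{n-2}2\rfloor$. Write $g_\xi$ in the coordinates $y$ as the exponential of a symmetric matrix function. Let $T=\sum_{j=2}^NT_j$ be the Taylor polynomial of order $N$ of this function, with $T_j$ homogeneous of degree $j$, and let $|T_j|$ be the norm of the coefficients of $T_j$. Then $T$ is trace-free and $T_{il}y_l=0$. Set
$$\varrho^2:=\delta^{n-2}+\sum_{j=2}^N|T_j|^2\int(\delta+d)^{2j-2}\theta_a^2.$$

\begin{lemma}\label{L4}
For all $\xi$ and all small $\delta$, there is $v\ge0$ with $\|v-B_a\|\le C\varrho$ and $\max_{t>0}J_0(tv)\le c_0-c\varrho^2$.
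\end{lemma}

\begin{proof}
As $\max_tJ_0(tv)=\frac1n(\|v\|^2/\|v\|_{2^*}^2)^{n/2}$, the second inequality amounts to
\begin{equation}\label{def}
\|v\|^2-S\|v\|_{2^*}^2\le-c\varrho^2.
\end{equation}
If $n=4,5$, then $\varrho^2=\delta^{n-2}$, and this is Schoen's estimate~\cite{Sch}. The test function of \cite{EPV} is within $O(\delta^m)$ of $B_a$, and the expansions in the proof of \cite[Lemma~4.1]{EPV} give \eqref{def}, because the mass is a positive continuous function of $\xi$.

For $n\ge6$ we use the main estimate of Brendle~\cite{Bre1} (its analogue with boundary is in \cite{BCh}). It reads as follows. For $r$ small and $2\delta\le r$, there is a positive function $v$ obtained by gluing $\Lambda_\xi(U_\delta+w)$ to the matching multiple of $\delta^mG(\cdot,\xi)$ on $\{r\le|y|\le2r\}$, where
$$|w|+(\delta+|y|)|\nabla w|\le C\sum_j|T_j|(\delta+|y|)^jU_\delta,$$
such that, with constants independent of $\xi$,
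\begin{multline}\label{Bre}
\delta^{2-n}\big(\|v\|^2-S\|v\|_{2^*}^2\big)\le-\mathcal I(\xi,r)-c_1\sum_j|T_j|^2\int_{|y|<r}(\delta+|y|)^{2j+2-2n}dy\\
+C_1\sum_j|T_j|\,r^{j+2-n}+C_1r^{2N+4-n}+C_r\delta.
\end{multline}
The flux integral $\mathcal I(\xi,r)$ is continuous in $\xi$. If $T=0$ at $\xi$, then as $r\to0$ it tends to a positive multiple of the ADM mass of $(M\setminus\{\xi\},G(\cdot,\xi)^{4/(n-2)}g)$.

For fixed $r$, the bound on $w$ gives $\|v-B_a\|\le C_r\varrho$. Fix $\bar\xi\in M$. If $T\ne0$ at $\bar\xi$, take any small $r$. Since $2j+2-2n\le-n$, the first sum in \eqref{Bre} tends to $+\infty$ as $\delta\to0$, uniformly for $\xi$ near $\bar\xi$. If $T=0$ at $\bar\xi$, the mass is positive by the positive mass theorem, and $2N+4-n>0$. We then choose $r$ with $\mathcal I(\bar\xi,r)>C_1r^{2N+4-n}$. In both cases \eqref{def} holds for $\xi$ near $\bar\xi$ and $\delta$ small. Finitely many such neighborhoods cover $M$.
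\end{proof}

The function $v$ need not belong to $W_a+K_a^\perp$. The next lemma shows that this does not matter.

\begin{lemma}\label{L5}
The function $u:=u_{0,a}$ satisfies $\|u-B_a\|\le C\varrho$ and $\|\nabla J_0(u)\|=o(\varrho)$.
\end{lemma}

\begin{proof}
The coordinate expression of the scalar curvature gives
$$\big|\Scal_{g_\xi}-\partial_i\partial_lT_{il}\big|\le C\sum_j|T_j||y|^j+C|y|^{N-1}.$$
Since $2N+4>n$, we have $\int d^{2N}\theta_a^2=O(\delta^{n-2})$. Hence $\|dE_a\|_2\le C\varrho$ by \eqref{err}. So $\|\nabla J_0(B_a)\|=\|B_a-W_a\|\le C\varrho$, and Proposition~\ref{P2}(i) gives the first assertion.

Let $Y_{a,0}:=\Lambda_\xi\chi\,\delta\partial_\delta U_\delta$ and $Y_{a,l}:=-\Lambda_\xi\chi\,\delta\partial_lU_\delta$. By \eqref{app1} in the appendix and the first assertion,
$$\langle\nabla J_0(u),Z_{a,l}\rangle=\langle\nabla J_0(B_a),Y_{a,l}\rangle+o(\varrho)=\int E_aY_{a,l}+o(\varrho).$$
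Since $T$ is trace-free and $T_{il}y_l=0$, two integrations by parts show that $\partial_i\partial_lT_{il}$ is orthogonal in $L^2(dy)$ to all test functions of the form $\psi(|y|)$ or $y_j\psi(|y|)$. Therefore
$$\Big|\int E_aY_{a,l}\Big|\le C\sum_j|T_j|\int d^j\theta_a^2+C\int d^{N-1}\theta_a^2.$$
By the Cauchy--Schwarz inequality, the sum is at most $C\varrho\,\|d\theta_a\|_2=o(\varrho)$. The last integral is $O(\delta^{N+1}|\ln\delta|+\delta^{n-2})=o(\delta^m)$, because $N+1>m$. As $\nabla J_0(u)\in K_a$, the second assertion follows.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{P3}]
Take $v$ from Lemma~\ref{L4}. Choose $t=1+O(\varrho)$ such that $\psi:=tv-u$ is orthogonal to $W_a$. Then $\|\psi\|\le C\varrho$. By Taylor's formula, Lemma~\ref{L5} and \eqref{app2} in the appendix,
$$J_0(tv)=J_0(u)+\langle\nabla J_0(u),\psi\rangle+\tfrac12\langle\nabla^2J_0(W_a)\psi,\psi\rangle+o(\varrho^2)\ge J_0(u)-o(\varrho^2).$$
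Hence $f_0(a)\le-c\varrho^2+o(\varrho^2)\le-\frac c2\delta^{n-2}$ for small $\delta$.
\end{proof}

\section{Existence of $k$-bubbles}\label{S5}

We first estimate the cost of adding one bubble. The error is measured against the interaction alone, so no expansion of $f_\eps$ is required.

\begin{proposition}\label{P4}
Let $k\ge2$, $\ba=(\ba',a_k)\in\mathcal D_k$ and $q:=\sum_{i<k}q_{ik}$. Then
$$-Cq\le\mathcal F_\eps(\ba)-\mathcal F_\eps(\ba')-f_\eps(a_k)\le-cq.$$
\end{proposition}

\begin{proof}
Let $u':=u_{\eps,\ba'}\asymp\sum_{i<k}\theta_i$, $u'':=u_{\eps,a_k}\asymp\theta_k$ and $v:=u'+u''$. Then
$$\nabla J_\eps(v)=\nabla J_\eps(u')+\nabla J_\eps(u'')-L^{-1}(v^p-u'^p-u''^p),$$
and the first two terms lie in $K_\ba$. Fix $\frac12<\beta<\min(1,\frac p2)$. The inequality $(x+y)^p-x^p-y^p\le C(x^{p-\beta}y^\beta+x^\beta y^{p-\beta})$ and \eqref{basic} give $\|\Pi^\perp\nabla J_\eps(v)\|\le Cq^\beta$. Next, $u'-W_{\ba'}$ is orthogonal to $K_{\ba'}$, and its scalar product with $Z_{a_k,l}$ is $O(\int W_{\ba'}\theta_k^p)=O(q)$. The same holds with the roles exchanged, so $\|\Pi(v-W_\ba)\|\le Cq$. By Proposition~\ref{P2}(iii), $J_\eps(u_{\eps,\ba})=J_\eps(v)+o(q)$.

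Similarly, $\langle\nabla J_\eps(u'),u''\rangle$ and $\langle\nabla J_\eps(u''),u'\rangle$ are $o(q)$. Averaging these two relations, we obtain
$$J_\eps(v)-J_\eps(u')-J_\eps(u'')=\frac12\int(u'^pu''+u'u''^p)-\int Q(u',u'')+o(q),$$
where
$$Q(x,y):=\frac{(x+y)^{2^*}-x^{2^*}-y^{2^*}}{2^*}=p\int_0^x\!\!\int_0^y(s+t)^{p-1}\,ds\,dt.$$
We conclude in the manner of Bahri--Coron~\cite{BC}. Since $(s+t)^{p-1}>\frac12(s^{p-1}+t^{p-1})$, the ratio $Q(x,y)/(x^py+xy^p)$ exceeds $\frac12$. It depends only on $x/y$ and tends to $1$ at $0$ and at $\infty$. So it lies in $[\frac12+c,C]$. Finally, $\int(u'^pu''+u'u''^p)\asymp q$ by \eqref{basic}.
\end{proof}

Let $t=t(\ba):=\max_i\delta_i$. Iterating Proposition~\ref{P4} and using \eqref{up}, we get
\begin{equation}\label{upk}
\mathcal F_\eps(\ba)\le C\eps\tau(t)-c\,t^{n-2}-c\sum_{i\ne j}q_{ij}.
\end{equation}
Hence, for small $\eps$, the set $\{\mathcal F_\eps>0\}$ lies in the interior of $\mathcal D_k$, and critical points in this set give a $k$-bubble family.

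\begin{proof}[Proof of Theorem~\ref{T3} for $n\ge6$]
We adapt the induction in the proof of \cite[Theorem~1.4]{EPV}. Let $M_0:=0$ and $M_l:=\sup_{\mathcal D_l}\mathcal F_\eps$ for $l\le k$. We show that $M_l>M_{l-1}$ and that $M_l$ is attained. For $l=1$ this was done in Section~\ref{S2}.

By Proposition~\ref{P4} and symmetry,
\begin{equation}\label{each}
f_\eps(a_i)\ge\mathcal F_\eps(\ba)-M_{l-1}\qquad\text{for all }\ba\in\mathcal D_l\text{ and }i\le l.
\end{equation}
If $M_l>M_{l-1}$, then \eqref{each} and \eqref{up} keep all the $\delta_i$ away from $0$ along a maximizing sequence, so $M_l$ is attained.

It remains to prove $M_l>M_{l-1}$, given a maximizer $\ba'$ for $M_{l-1}>M_{l-2}$. Choose $\xi$ with $h(\xi)\ge\frac12\max h$ at distance at least $c=c(k,h)$ from the centers of $\ba'$. Let $a=(\delta,\xi)$, and let $\delta\to0$ with $\eps$ fixed. By Proposition~\ref{P4} and \eqref{low},
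$$\mathcal F_\eps(\ba',a)\ge M_{l-1}+c\,\eps\delta^2-C\delta^m\sum_{i<l}\delta_i^m-o(\delta^2).$$
If $n\ge7$, then $m>2$, and the right-hand side exceeds $M_{l-1}$ for small $\delta$. If $n=6$, then $f_\eps(a_i)>0$ for $i<l$ by \eqref{each}. By \eqref{loc} and our assumption, $|\Weyl_g(\xi_i)|\ge c$ for small $\eps$. Then \eqref{f0} and \eqref{fe} give $\delta_i^2\ln\frac1{\delta_i}\le C\eps$. So $\sum\delta_i^2=o(\eps)$ as $\eps\to0$, and the same conclusion holds.
\end{proof}

For $n=4,5$ we have $m<2$, and adding a small bubble lowers the reduced energy. We therefore look for a saddle point. Put $\omega(t):=\eps\tau(t)t^{2-n}$, which equals $\eps\ln\frac1t$ or $\eps/t$. Fix distinct points $\xi_1^0,\dots,\xi_k^0$ in $\{h>0\}$. If $\ba$ has these centers and $t$ is small, then \eqref{f0}, \eqref{low} and Proposition~\ref{P4} give $\mathcal F_\eps(\ba)\ge t^{n-2}(c\,\omega(t)-C)$. Choose $\omega_0$ with $c\,\omega_0-C\ge2$. Define $t_\eps\to0$ by $\omega(t_\eps)=\omega_0$, and let $\ell:=t_\eps^{n-2}$. Then
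\begin{equation}\label{link}
\mathcal F_\eps(\ba)\ge2\ell\qquad\text{if }t(\ba)=t_\eps\text{ and }\xi_i=\xi_i^0\text{ for all }i.
\end{equation}
On the set $\{\mathcal F_\eps\ge\ell\}$, \eqref{upk} gives $\omega(t)\ge c$. It also gives $\tau(t)\ge c\,\tau(t_\eps)$, hence $t\ge c\,t_\eps$. Thus on this set
\begin{equation}\label{set}
c\le\omega(t)\le C,\qquad q_{ij}\le Ct^{n-2}.
\end{equation}
For $\beta\in(0,1)$, consider the cone $\Gamma:=\{\ba\in((0,\infty)\times M)^k:\ \delta_i\ge\beta t\text{ for all }i\}$ and the set $X:=\Gamma\cap\{\mathcal F_\eps\ge\ell\}$. For small $\eps$, $X$ is a compact subset of the interior of $\mathcal D_k$, on which $d_g(\xi_i,\xi_j)\ge c\beta$ by \eqref{set}. In Section~\ref{S6} we prove:

\begin{lemma}\label{L6}
If $\beta$ is small, then for all small $\eps$ we have $\partial_{\delta_i}\mathcal F_\eps<0$ at the points of $X$ where $\delta_i=\beta t$.
\end{lemma}

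\begin{proof}[Proof of Theorem~\ref{T3} for $n=4,5$]
Suppose that $\mathcal F_\eps$ has no critical point in $X$. At a point of $X\cap\partial\Gamma$, the sum of the fields $\partial_{\delta_i}$ over the indices with $\delta_i=\beta t$ points strictly into $\Gamma$, and it decreases $\mathcal F_\eps$ by Lemma~\ref{L6}. A partition of unity then gives a smooth vector field near $X$ which strictly decreases $\mathcal F_\eps$ and points into $\Gamma$ along $\partial\Gamma$. Multiply it by $(\mathcal F_\eps-\ell)_+$ and extend it by zero. This defines a semiflow $\Phi_T$ on $\Gamma$ which preserves $X$ and fixes all other points. For large $T$ we have $\mathcal F_\eps<2\ell$ on $\Phi_T(X)$.

Let $\iota(t,\xi):=((t,\xi_i))_i\in\Gamma$ and $\pi(\ba):=(t(\ba),\xi)$. The self-map $\pi\circ\Phi_T\circ\iota$ of $(0,\infty)\times M^k$ is homotopic to the identity through maps which equal the identity outside a compact set. It has degree one modulo two, so it takes the value $(t_\eps,\xi^0)$. By \eqref{link}, $\Phi_T(X)$ then contains a point where $\mathcal F_\eps\ge2\ell$, a contradiction.
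\end{proof}

\section{A first derivative estimate}\label{S6}

\begin{proof}[Proof of Lemma~\ref{L6}]
Here $n\in\{4,5\}$, so $p\ge2$. The constants $c,C$ do not depend on $\beta$, the constants $C_\beta$ may, and $o(\cdot)$ refers to $\eps\to0$ with $\beta$ fixed. Write $W:=W_\ba$ and $Z:=Z_{a_i,0}$, so that $LZ=pB_i^{p-1}D_0B_i$.

By \eqref{err}, $|E_a|+|D_0E_a|\le C\delta^md^{4-n}$, and the Green potential of $d^{4-n}$ is bounded. Hence
$$|W_j-B_j|\le C\delta_j^m,\qquad|Z-D_0B_i|\le C\delta_i^m.$$
The centers are separated and the scales are comparable. So at each point of $M$, every $\theta_j$ is at least $t^m/C_\beta$, and all but at most one are at most $C_\beta t^m$. Expanding around the largest one, we find
\begin{gather}
\Big|W^p-\sum_jB_j^p\Big|+\big|pW^{p-1}Z-LZ\big|\le C_\beta t^m\sum_j\theta_j^{p-1},\label{pw1}\\
\Big|\Big(\sum_jB_j^p-W^p\Big)Z+\sum_{j\ne i}W_j\,LZ\Big|\le C\delta_i^m\theta_i^p+C_\beta t^{2m}\sum_j\theta_j^{p-1}.\label{pw2}
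\end{gather}
For $n\le5$, both $\theta_j$ and $\theta_j^{p-1}$ have $L^{2n/(n+2)}$-norm $O(t^m)$. So \eqref{pw1} shows that $\|\nabla J_\eps(W)\|$ and $\|\nabla^2J_\eps(W)Z\|$ are $o(t^m)$. Since $\nabla^2J_\eps$ is Lipschitz on bounded sets, Proposition~\ref{P2}(i)--(ii) gives
$$\delta_i\partial_{\delta_i}\mathcal F_\eps=\langle\nabla J_\eps(W),Z\rangle+o(t^{2m})=\int\Big(\sum_jB_j^p-W^p\Big)Z+\eps\int hWZ+o(t^{2m}).$$
We have $\int\theta_i^p\le C\delta_i^m$, $\int\theta_j^{p-1}=o(1)$, and $\int\theta_i\theta_j\le C_\beta t^{2m}$ for $j\ne i$. By \eqref{pw2},
$$\delta_i\partial_{\delta_i}\mathcal F_\eps\le-\sum_{j\ne i}\int W_j\,LZ+C\delta_i^{2m}+C\eps\tau(\delta_i)+o(t^{2m}).$$
Let $A:=\int_{\R^n}U_1^p$. The densities $\delta_j^{-m}B_j^p$ and $\delta_i^{-m}LZ$ concentrate at $\xi_j$ and $\xi_i$, with total masses tending to $A$ and $mA$. Therefore
$$\int W_j\,LZ=\big(mA^2G(\xi_i,\xi_j)+o(1)\big)(\delta_i\delta_j)^m.$$
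Now $G\ge c$, $\delta_i=\beta t$, and $\delta_j=t$ for some $j\ne i$. Using \eqref{set}, we conclude that
$$\delta_i\partial_{\delta_i}\mathcal F_\eps\le t^{2m}\Big(-c\beta^m+C\beta^{2m}+C\beta^2\big(1+\ln\tfrac1\beta\big)+o(1)\Big).$$
As $m<2$, this is negative if we choose first $\beta$ and then $\eps$ small.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Proposition~\ref{P2}. The construction is standard, but we need it for arbitrary ratios of scales and with a pointwise bound. Write $W:=W_\ba$, $K:=K_\ba$, and let $Y_{a,l}$ be as in the proof of Lemma~\ref{L5}.

\medskip\noindent\emph{Linear theory.} A direct computation shows that $LB_a-B_a^p$ and $LY_{a,l}-D_l(B_a^p)$ tend to zero in $L^{2n/(n+2)}$ as $\delta\to0$. Together with \eqref{basic}, this gives
\begin{equation}\label{app1}
\|W_i-B_i\|+\|Z_{a_i,l}-Y_{a_i,l}\|+\|\nabla J_\eps(W)\|+\|\nabla^2J_0(W)Z_{a_i,l}\|=o(1),
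\end{equation}
and the Gram matrix of the $Z_{a_i,l}$ tends to a positive diagonal matrix.

The operator $\mathcal T:=\Pi^\perp\nabla^2J_0(W)$ on $K^\perp$ is a compact perturbation of the identity. We claim that it has a uniformly bounded inverse for small $\eta$. Otherwise there is a sequence $\psi\in K^\perp$ with $\|\psi\|=1$ and $\mathcal T\psi\to0$, along which all $\delta_i$ and $q_{ij}$ tend to zero. By \eqref{app1}, $\nabla^2J_0(W)\psi\to0$. Rescale $\psi$ at $a_i$. By \eqref{basic}, $(W^{p-1}-W_i^{p-1})\theta_i\to0$ in $L^{2n/(n+2)}$, so any weak limit solves $\Delta\psi_\infty=pU_1^{p-1}\psi_\infty$ in $\R^n$. It is orthogonal to the derivatives of $U_1$ under translations and dilations, so it vanishes by Bianchi--Egnell~\cite{BE}. Hence $\int\theta_i^{p-1}\psi^2\to0$ for each $i$, and
$$1=\langle\nabla^2J_0(W)\psi,\psi\rangle+p\int W^{p-1}\psi^2\to0,$$
which is absurd.

In $\R^n$ one has $\int|\nabla\psi|^2\ge p\int U_1^{p-1}\psi^2$ whenever $\int U_1^p\psi=0$, see \cite{BE}. The same rescaling therefore gives
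\begin{equation}\label{app2}
\langle\nabla^2J_0(W_a)\psi,\psi\rangle\ge-o(1)\|\psi\|^2\qquad\text{if }\langle\psi,W_a\rangle=0.
\end{equation}

\medskip\noindent\emph{A pointwise estimate.} Let $d\mu:=W^{2^*}dv_g$, a measure of bounded mass. Let $\psi:=\mathcal T^{-1}\Pi^\perp L^{-1}(W^pF_1+WF_2)$ with $F_1,F_2$ bounded. We claim that
\begin{equation}\label{app3}
\|\psi/W\|_\infty\le CA,\qquad A:=\|F_1\|_{L^n(\mu)}+\|F_2\|_\infty.
\end{equation}
Indeed, $\|\psi\|\le CA$, and $L\psi=pW^{p-1}\psi+W^pF_1+WF_2+Lz$ with $z\in K$ and $\|z\|\le CA$. So $\psi$ is bounded, by linear regularity theory, and $|z|\le CAW$. We have $L^{-1}W\le CW$. H\"older's inequality and \eqref{conv} with $\beta=\frac n{n-1}$ give $|L^{-1}(W^pF)|\le C\|F\|_{L^n(\mu)}W$ for any $F$. Hence
$$\|\psi/W\|_\infty\le C\|\psi/W\|_{L^n(\mu)}+CA.$$
Since $\|\psi/W\|_{L^{2^*}(\mu)}=\|\psi\|_{2^*}\le CA$, interpolation between $L^{2^*}(\mu)$ and $L^\infty$ yields \eqref{app3}.

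\medskip\noindent\emph{The fixed point.} The condition $\Pi^\perp\nabla J_\eps(W+\phi)=0$ reads
$$\phi=\mathcal T^{-1}\Pi^\perp L^{-1}\Big[\Big(W^p-\sum_iB_i^p\Big)+\big((W+\phi)_+^p-W^p-pW^{p-1}\phi\big)-\eps h(W+\phi)\Big].$$
Since $\nabla^2J_0$ is uniformly continuous on bounded sets, the right-hand side is a contraction of a fixed small ball of $K^\perp$. This gives $\phi$ and the norm bounds in (i). The implicit function theorem gives the $C^1$-dependence.

The function $1-W^{-p}\sum B_i^p$ is bounded, and it is $o(1)$ in $L^{2n/(n+2)}(\mu)$, hence also in $L^n(\mu)$. If $|\phi|\le sW$ with $s\le\frac12$, then by \eqref{app3} the image of $\phi$ is bounded by $(o(1)+Cs^2)W$. So for each small $s$, the closed set $\{|\phi|\le sW\}$ is invariant once $o(1)$ is small enough, and it contains the fixed point. This proves (i).

The formula for $\partial_\eps\mathcal F_\eps$ holds because $\partial_\eps\phi\in K^\perp$. Differentiating $\langle\phi,Z_{a_i,l}\rangle=0$ and using \eqref{basic}, we get $\|\Pi D\phi\|\le C\|\phi\|$, which gives the formula for $D\mathcal F_\eps$. At a critical point, it yields $\|\nabla J_\eps(u)\|\le C\|\phi\|\,\|\nabla J_\eps(u)\|$, so $\nabla J_\eps(u)=0$. Since $\frac12W\le u\le\frac32W$, $u$ is a positive classical solution. This proves (ii).

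For (iii), let $v':=v-\Pi(v-W)$. Then $|J_\eps(v)-J_\eps(v')|\le A\|\nabla J_\eps(v)\|+CA^2$. The contraction property gives
$$\|v'-u\|\le C\|\Pi^\perp\nabla J_\eps(v')\|\le C\big(\|\Pi^\perp\nabla J_\eps(v)\|+A\big).$$
Finally, $|J_\eps(v')-J_\eps(u)|\le C\|v'-u\|^2$, because $v'-u$ is orthogonal to $\nabla J_\eps(u)$.\qed

\end{document}
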